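# Universal minimal flows and invariant measures of group extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1\to H\to G\to K\to 1$ be an extension of Polish groups. Jahel and Zucker proved that if the universal minimal flows $M(H)$ and $M(K)$ are metrizable, then so is $M(G)$, and that under these hypotheses unique ergodicity passes from $H$ and $K$ to $G$. We strengthen both theorems. When $M(H)$ is metrizable and $K$ is arbitrary, we give an exact formula for $M(G)$. It describes the fibers of $M(G)\to M(K)$, answering a question of Jahel and Zucker, and shows that Ramsey degrees are multiplicative. We also remove both metrizability hypotheses from the theorem on unique ergodicity. The method shows that the universal minimal flow of every uniquely ergodic Polish group has a comeager orbit.

## 1. Introduction

All groups are Hausdorff. A *flow* is a continuous left action on a nonempty compact Hausdorff space. We write $M(G)$ for the universal minimal flow of $G$, and $P_G(X)$ for the set of $G$-invariant Radon probability measures on $X$. The group $G$ is *uniquely ergodic* if $P_G(M(G))$ is a singleton [AKL].

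An *extension*
$$1\to H\to G\xrightarrow{\ \pi\ }K\to 1 \tag{E}$$
consists of a topological group $G$, a closed normal subgroup $H$, and the quotient $K=G/H$. It induces a $G$-map $p\colon M(G)\to M(K)$, whose fibers are $H$-flows.

For an open subgroup $U\le G$, the *Ramsey degree* $m_G(U)\in\mathbb N\cup\{\infty\}$ is the least $m$ such that every finite coloring of $G/U$ has a coloring with at most $m$ colors in its orbit closure.

### Previous results

Jahel and Zucker [JZ1] proved the following for Polish groups with $M(H)$ and $M(K)$ both metrizable.

- $M(G)$ is metrizable, and the fibers of $p$ are minimal $H$-flows (Theorem 1.1).
- If $H$ and $K$ are uniquely ergodic, then so is $G$ (Theorem 1.2).
- If $G$ is non-Archimedean, then $m_G(U)\le m_H(U\cap H)\,m_K(\pi U)$ (Proposition 6.3).

They asked whether every fiber is isomorphic to $M(H)$ (Question 7.1), and whether every uniquely ergodic Polish group has a metrizable universal minimal flow (Question 7.6).

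Basso and Zucker generalized the first result twice. A group is *CAP* if, in each of its flows, the minimal subflows form a closed set in the Vietoris topology. (This is one of several equivalent definitions.) A Polish group is CAP exactly when its universal minimal flow is metrizable. In [BZ1] they show that CAP groups are closed under extensions, and they compute the universal minimal flows of direct products of CAP groups. In [BZ2] they prove closure under extensions for the larger class of groups with *tractable minimal dynamics*. The Polish members of this class are the groups whose universal minimal flow has a comeager orbit.

Formulas for $M(G)$ are also known when $H$ or $K$ is compact and $\pi$ has a suitable cross section, by Kechris–Sokić [KS] and Bartošová [Ba]. Toward Question 7.6, countably infinite discrete groups are not uniquely ergodic [We], and neither are noncompact locally compact Polish groups [JZ2].

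### New results

The first theorem reduces every extension with CAP kernel to an extension with compact kernel. It assumes nothing about $K$ and needs no cross section.

**Theorem A.** *In* (E), *suppose that $H$ is CAP, for example Polish with $M(H)$ metrizable. Let $A$ be the compact group of automorphisms of the flow $M(H)$. There is a canonical extension $1\to A\to L\to K\to 1$, and the following hold.*

1. *With $A$ acting diagonally,*
$$M(G)\cong\bigl(M(H)\times M(L)\bigr)/A,\qquad M(K)\cong M(L)/A,$$
*and $p$ is induced by the second projection. The fiber over the orbit $Az$ is the $H$-flow $M(H)/A_z$, where $A_z$ is the stabilizer of $z\in M(L)$.*
2. *Every $A_z$ is contained in the center of $A$.*
3. *Suppose that $K$ is non-Archimedean, or $K$ is locally compact, or* (E) *splits continuously. Then every $A_z$ is trivial, so every fiber is isomorphic to $M(H)$.*
4. *For every open subgroup $U\le G$,*
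$$m_G(U)=m_H(U\cap H)\,m_K(\pi U).$$

*Part (2) is sharp: for every compact metrizable group $H$ and every closed central subgroup $B\le H$, there is a Polish extension* (E) *with $M(K)$ a point and $M(G)\cong H/B$.*

Thus Question 7.1 of [JZ1] has a negative answer in general. It has a positive answer for non-Archimedean groups and for semidirect products.

A group is *$\omega$-narrow* if it is covered by countably many translates of each identity neighborhood. All Polish groups and all $\sigma$-compact groups are $\omega$-narrow.

**Theorem B.** *In* (E), *suppose that $H$ is $\omega$-narrow and uniquely ergodic. Then each fiber $p^{-1}(y)$ carries exactly one $H$-invariant probability measure $\mu_y$, and $\mu_y$ depends continuously on $y$. The map*
$$p_*\colon P_G(M(G))\to P_K(M(K))$$
*is an affine homeomorphism with inverse $\lambda\mapsto\int\mu_y\,d\lambda(y)$. In particular, $G$ is uniquely ergodic if and only if $K$ is.*

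So uniquely ergodic Polish groups are closed under extensions, with no metrizability assumption. They are also closed under countable products and wreath products (Corollary 6.2).

**Theorem C.** *Every uniquely ergodic $\omega$-narrow group has tractable minimal dynamics. In particular, the universal minimal flow of a uniquely ergodic Polish group has a comeager orbit.*

Noncompact locally compact groups never have tractable minimal dynamics [BZ2], so Theorem C extends the results of [We] and [JZ2] quoted above. It does not settle Question 7.6, but reduces it to groups whose universal minimal flow has a comeager orbit. Whatever the answer to that question, Theorem B applies to quotients with nonmetrizable $M(K)$, such as $K=\mathbb Z$.

### Sources of ideas

Viewing $M(G)$ as an $H$-flow with dense almost periodic points is the idea of [JZ1]. Lifting group automorphisms to universal flows is classical; see for example [DG].

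Theorems B and C rest on a uniform ergodic theorem, Theorem 6.1. Its proof is inspired by Lotz's passage from strong to uniform convergence for operators on $L^\infty$ [Lo], and by Pachl's Schur property for measures on metric spaces [Pa] (see also [HSWZ]). It also uses Day's convexity argument, in the form given for topological groups by Schneider and Thom [ST].

## 2. Preliminaries

$C(X)$ denotes the real continuous functions with the supremum norm, and $C(X)^U$ denotes the $U$-invariant ones.

A *seminorm* on $G$ is a continuous function $N\colon G\to[0,\infty)$ with $N(1)=0$, $N(g^{-1})=N(g)$ and $N(gh)\le N(g)+N(h)$. For every identity neighborhood $V$ there is a seminorm $N\le1$ that equals $1$ outside $V$.

The greatest ambit $S(G)$ is the compactification of $G$ whose continuous functions are the bounded $F\colon G\to\mathbb R$ with $\sup_g|F(hg)-F(g)|\to0$ as $h\to1$. Its minimal subflows are copies of $M(G)$. For a subgroup $H\le G$, the closure of $H$ in $S(G)$ is $S(H)$, by Katětov's extension theorem for bounded uniformly continuous functions. So $M(H)$ embeds in $S(G)$ as an $H$-flow.

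We use three standard facts.

**(P1)** *$M(G)$ maps into every $G$-flow, and every $G$-map from a minimal flow to $M(G)$ is an isomorphism.*

This is Ellis's theorem. By taking a minimal subflow of a fiber product, one sees that two $G$-maps from $M(G)$ onto the same minimal flow differ by an automorphism of $M(G)$. So the choice of $p$ does not matter.

**(P2)** *In any extension* (E), *$C(M(G))^H=\{f\circ p:f\in C(M(K))\}$. In particular, $M(K)\cong M(G)/H$ if $H$ is compact.*

Indeed, the spectrum of $C(M(G))^H$ is a minimal $K$-flow that maps onto $M(K)$, and (P1) applies.

**(P3)** *If $W\le G$ is open and $Y$ is a $W$-flow, there is a $W$-map $M(G)\to Y$.*

To see this, give $\{F\in Y^G:F(gw)=w^{-1}F(g)\text{ for all }g\in G,\ w\in W\}$ the product topology and the action $(gF)(g')=F(g^{-1}g')$. This is a $G$-flow because $W$ is open. Evaluation at $1$ is a $W$-map from it to $Y$.

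For Polish $H$ with $M(H)$ metrizable, the CAP property follows directly from [JZ1, Propositions 3.1 and 3.2]. These say that, in any $H$-flow, the pairs of points lying in a common minimal subflow form a closed set.

## 3. The formula for $M(G)$

In Sections 3 and 4 we fix (E) with $H$ CAP, and write $M=M(H)$. Spaces of maps between compact spaces carry the topology of uniform convergence. Composition is then jointly continuous, and $\operatorname{Homeo}(M)$ is a topological group.

**Lemma 3.1.** *For every $H$-flow $X$, the space $\operatorname{Hom}_H(M,X)$ of $H$-maps is compact.*

*Proof.* By (P1), the minimal subflows of $M\times X$ are exactly the graphs of $H$-maps $M\to X$. Since $H$ is CAP, every net of $H$-maps has a subnet $(\theta_i)$ whose graphs converge to the graph of an $H$-map $\theta$. For an open entourage $D$ of $X$, the open set $\{(x,y):(\theta x,y)\in D\}$ contains the graph of $\theta$. It therefore eventually contains the graph of $\theta_i$. Thus $\theta_i\to\theta$ uniformly. ∎

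In particular, $A=\operatorname{Hom}_H(M,M)$ is a compact subgroup of $\operatorname{Homeo}(M)$. It acts freely on $M$, by minimality.

**Proposition 3.2.** *If the action of $H$ on $M$ extends to a continuous action of $G$, then $M(G)\cong M\times M(K)$ with the diagonal action.*

*Proof.* The group $H$ acts minimally on $M$ and trivially on $M(K)$. So every subflow of $M\times M(K)$ has the form $M\times Z$, with $Z$ a subflow of $M(K)$. Hence the product is minimal.

Let $X$ be any $G$-flow. As $H$ is normal, $g\cdot\theta=g\circ\theta\circ g^{-1}$ defines a continuous action of $G$ on the nonempty compact space $\operatorname{Hom}_H(M,X)$. The subgroup $H$ acts trivially, so this space is a $K$-flow. Choose a $K$-map $z\mapsto\theta_z$ from $M(K)$ into it. Then $(x,z)\mapsto\theta_z(x)$ is continuous, and $\theta_{gz}(gx)=g\theta_z(x)$. So $M\times M(K)$ maps into every $G$-flow. ∎

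The CAP hypothesis cannot be weakened here: by [BZ1], $M(H\times H)\cong M(H)\times M(H)$ holds only if $H$ is CAP.

In general the action of $H$ on $M$ does not extend to $G$. We show that it does extend to a group that covers $G$ with compact kernel. Define the closed subgroup
$$\widetilde G=\{(g,\varphi)\in G\times\operatorname{Homeo}(M):\ \varphi(hx)=(ghg^{-1})\varphi(x)\text{ for all }h\in H,\ x\in M\}.$$
Let $q\colon\widetilde G\to G$ be the first projection. Its kernel is $\{1\}\times A$, which we identify with $A$.

**Lemma 3.3.** *The homomorphism $q$ is surjective and open.*

*Proof.* For $g\in G$, the action $h*x=(ghg^{-1})x$ makes $M$ into a universal minimal $H$-flow. An isomorphism $\varphi$ from the original flow to this one satisfies $(g,\varphi)\in\widetilde G$. So $q$ is surjective.

For openness, it suffices to show that every net $g_i\to1$ in $G$ has a subnet with lifts tending to the identity. Choose $(g_i,\varphi_i)\in\widetilde G$, and regard $M$ as an $H$-subflow of $S(G)$. Define
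$$\theta_i\colon M\to S(G),\qquad\theta_i(x)=g_i\varphi_i^{-1}(x).$$
Since $\varphi_i^{-1}(hx)=(g_i^{-1}hg_i)\varphi_i^{-1}(x)$, each $\theta_i$ is an $H$-map. By Lemma 3.1, we may assume that $\theta_i$ converges uniformly to an $H$-map $a$.

Now $g_i^{-1}\to\mathrm{id}$ uniformly on $S(G)$, so $\varphi_i^{-1}=g_i^{-1}\theta_i\to a$ uniformly. Hence $a$ takes values in $M$, that is, $a\in A$. The lifts $(g_i,\varphi_ia)$ converge to the identity. ∎

Let $\widetilde H=\{(h,\ x\mapsto hx):h\in H\}$. This is a closed subgroup of $\widetilde G$ isomorphic to $H$. It is normal by the defining equation of $\widetilde G$, and it meets $A$ trivially. Put
$$L=\widetilde G/\widetilde H.$$
The compact group $A$ embeds in $L$ as a normal subgroup. By Lemma 3.3, we have isomorphisms of topological groups $\widetilde G/A\cong G$ and $L/A\cong K$.

**Proof of Theorem A(1).** The group $\widetilde G$ acts on $M$ through its second coordinate, extending the action of $\widetilde H$. Proposition 3.2 gives $M(\widetilde G)\cong M\times M(L)$. By (P2),
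$$M(G)\cong(M\times M(L))/A\quad\text{and}\quad M(K)\cong M(L)/A.$$
The map $[x,z]\mapsto Az$ is a $G$-map, so we may take it to be $p$.

For fixed $z$, the map $x\mapsto[x,z]$ is an $H$-map from $M$ onto $p^{-1}(Az)$. Moreover, $[x,z]=[x',z]$ exactly when $x'\in A_zx$. So the fiber is $M/A_z$. ∎

## 4. Stabilizers and Ramsey degrees

By (P3), an element $a\in A$ has no fixed point in $M(L)$ provided that it has no fixed point in some flow of some open subgroup $W\le L$ containing $a$.

**Proof of Theorem A(2).** Suppose that $a,b\in A$ do not commute. By the Peter–Weyl theorem, there is an irreducible unitary representation $\rho$ of $A$, of finite dimension $n$, with $\rho(aba^{-1})\ne\rho(b)$.

Let $W$ be the stabilizer of the character of $\rho$ under conjugation by $L$. It contains $A$. It is open, because conjugation acts norm-continuously on the continuous functions on $A$, and distinct irreducible characters are orthonormal.

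For $w\in W$, the representations $\rho$ and $c\mapsto\rho(wcw^{-1})$ are unitarily equivalent. Since $\rho(A)$ spans the $n\times n$ matrices, there is a unique $\beta(w)\in\mathrm{PU}(n)$, acting on matrices by conjugation, with
$$\beta(w)(\rho(c))=\rho(wcw^{-1})\qquad(c\in A).$$
For the same reason, $\beta$ is a continuous homomorphism. We have $\beta(a)\ne1$. So $a$ has no fixed point when $W$ acts on $\mathrm{PU}(n)$ by left translation through $\beta$. Hence $a$ belongs to no $A_z$. ∎

**Proof of Theorem A(3).** *Suppose that $K$ is non-Archimedean.* Let $a\in A\setminus\{1\}$. Choose a seminorm $N\le1$ on $L$ with $N(a)=1$, and put
$$V=\{v\in L:N(v)<1/3\text{ and }N(ava^{-1})<1/3\}.$$
Take an open identity neighborhood $V_0$ with $V_0V_0\subseteq V$. Since $L/A$ is non-Archimedean, there is an open subgroup $W$ with $A\subseteq W\subseteq V_0A$. By compactness, $A\subseteq V_0A_0$ for some finite $A_0\subseteq A$. Thus $W\subseteq VA_0$.

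For $b\in A_0$, the function $F_b(w)=N(wb^{-1})$ extends continuously to $S(W)$. If $w=vb$ with $v\in V$, then $F_b(w)<1/3$, while
$$F_b(aw)=N(av)\ge N(a)-N(ava^{-1})>2/3.$$
Therefore $\max_{b\in A_0}\bigl(F_b(ax)-F_b(x)\bigr)\ge1/3$ for all $x\in W$, and by density for all $x\in S(W)$. So $a$ has no fixed point in $S(W)$.

*Suppose that $K$ is locally compact.* Then $L$ is locally compact. By Veech's theorem [Ve], a locally compact group acts freely on its universal minimal flow.

*Suppose that $s\colon K\to G$ is a continuous homomorphic section.* Then $\widetilde G$ is the semidirect product of $\widetilde H$ and $q^{-1}(s(K))$. The projection onto the second factor is
$$\gamma\mapsto\tilde h^{-1}\gamma,\qquad h=q(\gamma)\,s(\pi q(\gamma))^{-1},$$
where $\tilde h\in\widetilde H$ is the lift of $h$. It is continuous, so it induces a continuous homomorphism $L\to\widetilde G$ that is the identity on $A$. This makes $M$ an $L$-flow on which $A$ acts freely. As $M(L)$ maps into this flow, $A$ acts freely on $M(L)$. ∎

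**Lemma 4.1.** *For an open subgroup $U$ of any topological group $G$, we have $m_G(U)=\dim C(M(G))^U$ in $\mathbb N\cup\{\infty\}$.*

*Proof.* The orbit closure of a finite coloring of $G/U$ contains an image $Y$ of $M(G)$. Evaluation at the coset $U$ gives a $U$-invariant continuous function on $M(G)$, whose values include all colors used by members of $Y$. This proves $\le$.

Conversely, suppose that the dimension is at least $n$. Then $M(G)$ has disjoint nonempty $U$-invariant open subsets $O_1,\dots,O_n$. Fix $x\in M(G)$. Give $gU$ the color $i$ if $g^{-1}x\in O_i$, and give all remaining cosets the color $1$. Choose a finite $F\subseteq G$ with $FO_i=M(G)$ for every $i$. Every translate of $FU/U$ sees all $n$ colors. Hence every coloring in the orbit closure uses all $n$ colors. ∎

**Proof of Theorem A(4).** Put $V=U\cap H$. Evaluation at the coset $V$ maps $\operatorname{Hom}_H(M,[-1,1]^{H/V})$ continuously onto the unit ball of $C(M)^V$. Indeed, $f$ is the image of the map $\theta(x)(hV)=f(h^{-1}x)$. By Lemma 3.1 this ball is compact, so $C(M)^V$ is finite-dimensional. Its spectrum is therefore a finite set $T$, with $|T|=m_H(V)$.

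Let $\widetilde U=q^{-1}(U)$ and $\widetilde V=\widetilde U\cap\widetilde H$. Let $W\cong\widetilde U/\widetilde V$ be the image of $\widetilde U$ in $L$. This is an open subgroup containing $A$, and $W/A=\pi U$. Since $\widetilde U$ normalizes $\widetilde V$, the group $W$ acts continuously on $T$. Taking $\widetilde V$-invariants first, we get
$$C(M(G))^U\cong C(M\times M(L))^{\widetilde U}\cong C(T\times M(L))^W.$$

Let $\Gamma$ be the image of $W$ in the permutation group of $T$. By (P3) there is a $W$-map $\kappa\colon M(L)\to\Gamma$, where $W$ acts on $\Gamma$ by left translation. The homeomorphism $(t,z)\mapsto(\kappa(z)^{-1}t,z)$ conjugates the diagonal action of $W$ to the action on the second coordinate alone. So $C(T\times M(L))^W$ is isomorphic to a direct sum of $|T|$ copies of
$$C(M(L))^W\cong C(M(K))^{\pi U}.$$
Now apply Lemma 4.1. ∎

**Proof of sharpness.** The unitary group $\mathrm U(\ell^2)$, with the strong operator topology, is extremely amenable [GM]. Hence so is $E=\mathrm U(\ell^2)^{\mathbb N}$. The compact metrizable abelian group $B$ has an embedding $j$ into the central subgroup $\mathbb T^{\mathbb N}$ of $E$. Put
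$$\Delta=\{(b,j(b)^{-1}):b\in B\},\qquad G=(H\times E)/\Delta.$$
Then $G$ is Polish and contains $H$ as a compact normal subgroup. The quotient $G/H\cong E/j(B)$ is extremely amenable. We have $M(H\times E)\cong H$ by Proposition 3.2, so (P2) gives $M(G)\cong M(H\times E)/\Delta\cong H/B$. ∎

The simplest counterexample to Question 7.1 is $1\to\mathbb T\to\mathrm U(\ell^2)\to\mathrm{PU}(\ell^2)\to1$.

## 5. A Schur property of universal minimal flows

In this section $H$ is an arbitrary topological group, and $M=M(H)$. Let $\mathcal B$ be the algebra of all bounded functions $\varphi\colon M\to\mathbb R$, not necessarily continuous, such that $\|\varphi\circ h-\varphi\|\to0$ as $h\to1$. It contains $C(M)$.

**Lemma 5.1.** *There is a positive, contractive, $H$-equivariant algebra homomorphism $R\colon\mathcal B\to C(M)$ that is the identity on $C(M)$.*

*Proof.* The algebra $\mathcal B$ is uniformly closed and $H$-invariant, and $H$ acts on it norm-continuously. So its spectrum $Y$ is an $H$-flow. The inclusion $C(M)\subseteq\mathcal B$ gives an $H$-map $Y\to M$. By (P1), this map is an isomorphism on any minimal subflow of $Y$, so it has a continuous equivariant section. Let $R$ be composition with that section. ∎

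Fix a seminorm $N$ on $H$. A real function $f$ on an $H$-set is *$cN$-Lipschitz* if $|f(hx)-f(x)|\le cN(h)$ for all $h$ and $x$. Bounded $cN$-Lipschitz functions on $M$ belong to $\mathcal B$, and $R$ preserves this Lipschitz condition.

Let $\mathcal L_c$ be the set of continuous $cN$-Lipschitz functions $M\to[0,1]$. It is closed under finite maxima and minima. Following the topometric approach of [BMT], put
$$\partial(x,y)=\sup_{f\in\mathcal L_1}|f(x)-f(y)|.$$
This is a lower semicontinuous pseudometric. So for finite $F\subseteq M$ and $\delta>0$, the set
$$F^\delta=\{x\in M:\partial(x,y)\le\delta\text{ for some }y\in F\}$$
is closed.

**Lemma 5.2.** *If $F,F'\subseteq M$ are finite and $F'\cap F^\delta=\emptyset$, then some $b\in\mathcal L_{1/\delta}$ equals $1$ on $F$ and $0$ on $F'$.*

*Proof.* We may assume that both sets are nonempty. For $x\in F$ and $y\in F'$, choose $f\in\mathcal L_1$ with $f(x)-f(y)>\delta$, replacing $f$ by $1-f$ if necessary. Let $b_{xy}=\min\bigl(1,(f-f(y))^+/\delta\bigr)$. Take $b=\max_x\min_yb_{xy}$. ∎

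We use **Phillips's lemma** [Ph]: if a sequence $(\lambda_k)$ in $(\ell^\infty)^*$ converges weak* to $0$, then $\sum_n|\lambda_k(e_n)|\to0$ as $k\to\infty$. Here the $e_n$ are the standard unit vectors.

**Theorem 5.3.** *Let $(\sigma_k)$ be a sequence of finitely supported signed measures on $M$, each of total variation at most $1$. Suppose that $\sigma_k(f)\to0$ for every $f\in C(M)$ that is $cN$-Lipschitz for some $c$. Then*
$$\sup_{f\in\mathcal L_1}|\sigma_k(f)|\to0.$$

*Proof.* Write $F_k$ for the support of $\sigma_k$. The hypotheses pass to subsequences.

**Step 1.** *Fix $c$. If $g_n\in\mathcal L_c$ and $\sum_ng_n\le1$ pointwise, then $\sup_k|\sigma_k(g_n)|\to0$ as $n\to\infty$.*

Fix $t>0$ and put $g_n'=(g_n-t)^+$. At each point, at most $1/t$ of the functions $g'_n$ are nonzero. So for $\alpha\in\ell^\infty$, the pointwise sum $\varphi_\alpha=\sum_n\alpha_ng_n'$ is bounded by $\|\alpha\|$ and is $(2c\|\alpha\|/t)N$-Lipschitz.

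The function $R\varphi_\alpha$ is continuous and satisfies the same two bounds. Hence the functionals $\lambda_k(\alpha)=\sigma_k(R\varphi_\alpha)$ converge weak* to $0$. Also $\lambda_k(e_n)=\sigma_k(g_n')$. Phillips's lemma gives $\sup_n|\sigma_k(g_n')|\to0$ as $k\to\infty$.

For each fixed $k$, we have $\sigma_k(g_n')\to0$ as $n\to\infty$, because $g_n'\to0$ pointwise. These two facts imply $\sup_k|\sigma_k(g_n')|\to0$. Since $\|g_n-g_n'\|\le t$ and $t$ is arbitrary, Step 1 follows.

**Step 2.** *Let $F\subseteq M$ be finite, let $\delta,\eta>0$, and put $c=1/\delta$. There is $b\in\mathcal L_c$, equal to $1$ on $F$, with the following property: if $g\in\mathcal L_{2c}$, $g\le b$, and $g=0$ on $F^\delta$, then $|\sigma_k(g)|\le\eta$ for all $k$.*

Suppose not. We construct a decreasing sequence of functions $b_n\in\mathcal L_c$, all equal to $1$ on $F$, starting with $b_0=1$. Given $b_n$, choose $k_n$ and $g_n\in\mathcal L_{2c}$ with
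$$g_n\le b_n,\qquad g_n=0\text{ on }F^\delta,\qquad|\sigma_{k_n}(g_n)|>\eta.$$
Apply Lemma 5.2 and take the minimum with $b_n$. This gives $b_{n+1}\le b_n$ in $\mathcal L_c$ that equals $1$ on $F$ and $0$ on $F_{k_n}\setminus F^\delta$.

The functions $g_n^*=\min(g_n,b_n-b_{n+1})$ belong to $\mathcal L_{2c}$, and $\sum_ng_n^*\le1$. Moreover, $g_n^*=g_n$ on $F_{k_n}$. Indeed, both vanish on $F^\delta$, and at the other points of $F_{k_n}$ we have $b_n-b_{n+1}=b_n\ge g_n$. So $|\sigma_{k_n}(g_n^*)|>\eta$ for all $n$, contradicting Step 1.

**Step 3.** *If the theorem fails, then after passing to a subsequence there are $\varepsilon,\delta\in(0,1)$ and $v_k\in\mathcal L_1$ such that*
$$|\sigma_k(v_k)|>\varepsilon/2,\qquad v_k=0\text{ on }F_j^\delta\text{ for all }j<k.\tag{1}$$

Along a subsequence, we can choose $f_k\in\mathcal L_1$ with $|\sigma_k(f_k)|>8\varepsilon$, for some fixed $\varepsilon\in(0,1)$. Passing to a further subsequence, we may assume that $(f_k)$ converges pointwise on the countable set $\bigcup_jF_j$. By the hypothesis on $(\sigma_k)$, we may also assume that $|\sigma_k(f_{k-1})|<4\varepsilon$.

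Then $d_k=(f_k-f_{k-1})/2$ is $N$-Lipschitz, tends to $0$ on each $F_j$, and satisfies $|\sigma_k(d_k)|>2\varepsilon$. Either its positive part or its negative part, call it $u_k\in\mathcal L_1$, satisfies $|\sigma_k(u_k)|>\varepsilon$.

Put $\delta=\varepsilon/4$. Pass to a subsequence of the pairs $(\sigma_k,u_k)$, indexed by $k\ge1$, such that $u_k\le\delta$ on $F_j$ whenever $j<k$. Then $u_k\le2\delta$ on $F_j^\delta$. So $v_k=(u_k-2\delta)^+$ satisfies (1).

**Step 4.** *Condition (1) is impossible.*

Put $c=1/\delta$. For $j\ge1$, let $b_j$ be given by Step 2 for $F=F_j$ and $\eta=\varepsilon2^{-j-2}$. Put $w_0=0$ and $w_j=\max(b_1,\dots,b_j)$. For $1\le j\le k$, define
$$g_{kj}=\min(v_k,w_j)-\min(v_k,w_{j-1}).$$
Then $g_{kj}\in\mathcal L_{2c}$, and
$$g_{kj}\le v_k,\qquad g_{kj}\le w_j-w_{j-1}\le b_j.$$
If $j<k$, then $g_{kj}$ vanishes on $F_j^\delta$, so $|\sigma_k(g_{kj})|\le\varepsilon2^{-j-2}$.

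On $F_k$ we have $w_k=1$, and hence $v_k=\sum_{j\le k}g_{kj}$. It follows that
$$|\sigma_k(g_{kk})|>\varepsilon/2-\sum_{j<k}\varepsilon2^{-j-2}\ge\varepsilon/4$$
for every $k$. But $\sum_kg_{kk}\le\sum_k(w_k-w_{k-1})\le1$. This contradicts Step 1. ∎

## 6. Unique ergodicity

For a finitely supported probability measure $\nu$ on $H$ and a function $f$ on an $H$-flow, put
$$T_\nu f(x)=\sum_h\nu(h)f(hx).$$

**Theorem 6.1.** *Let $H$ be $\omega$-narrow and uniquely ergodic, with invariant measure $\mu$ on $M=M(H)$. For every seminorm $N$ there are finitely supported probability measures $\nu_k$ on $H$ such that*
$$\sup_{f\in\mathcal L_1}\|T_{\nu_k}f-\mu(f)\|\to0.$$

*Proof.* **(a) Almost invariant measures.** By $\omega$-narrowness, there are $h_1,h_2,\ldots\in H$ with $\inf_iN(hh_i^{-1})=0$ for every $h\in H$. For a finitely supported signed measure $\tau$ on $H$, let
$$\|\tau\|_N=\sup\{|\tau(F)|:\ F\colon H\to[-1,1]\text{ is $N$-Lipschitz}\},$$
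where $H$ acts on itself by left translation. We claim that for each $k$ there is a finitely supported probability measure $\nu_k$ with
$$\sum_{i\le k}\|h_i\nu_k-\nu_k\|_N<1/k.\tag{2}$$

Suppose not. A linear functional dominated by $\|\cdot\|_N$ is integration against a bounded $N$-Lipschitz function. Apply the Hahn–Banach theorem to the convex set of tuples $(h_i\nu-\nu)_{i\le k}$. This gives bounded $N$-Lipschitz functions $F_1,\dots,F_k$ with
$$\sum_{i\le k}\bigl(F_i(h_ig)-F_i(g)\bigr)\ge1/k\qquad(g\in H).$$
These functions, and the inequality, extend to $S(H)$. Integrating against $\mu$ on $M\subseteq S(H)$ gives $0\ge1/k$. This proves the claim.

**(b) Convergence for a single function.** Let $f\in C(M)$ be $cN$-Lipschitz. For each $x\in M$, the function $g\mapsto f(gx)$ is $cN$-Lipschitz and bounded by $\|f\|$. So (2) gives $\|T_{\nu_k}(f\circ h_i-f)\|\to0$ for every $i$. Since $\|f\circ h-f\circ h_i\|\le cN(hh_i^{-1})$, we obtain
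$$\|T_{\nu_k}(f\circ h-f)\|\to0\qquad\text{for every }h\in H.\tag{3}$$

Next we show that the constant $\mu(f)$ lies in the closed convex hull of $\{f\circ h:h\in H\}$. Otherwise there are a signed Radon measure $\tau$ on $M$ and $\varepsilon>0$ with
$$\tau(f\circ h)\ge\mu(f)\tau(1)+\varepsilon\qquad(h\in H).$$
The weak* closed convex hull of $H\tau$ is an $H$-flow. It receives an $H$-map from $M$, so it carries an invariant measure, whose barycenter $\tau'$ is a fixed point. We have $\tau'(1)=\tau(1)$ and $\tau'(f)\ge\mu(f)\tau(1)+\varepsilon$. On the other hand, the positive and negative parts of $\tau'$ are invariant, so unique ergodicity gives $\tau'=\tau(1)\mu$. This is a contradiction.

The operators $T_{\nu_k}$ are contractions that fix constants. Combining the last paragraph with (3), we get $\|T_{\nu_k}f-\mu(f)\|\to0$.

**(c) Uniformity.** The number $\mu(f)=\mu(T_\nu f)$ lies between the minimum and the maximum of $T_\nu f$. So if the theorem fails, then along a subsequence there are $f_k\in\mathcal L_1$ and $x_k,y_k\in M$ with
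$$T_{\nu_k}f_k(x_k)-T_{\nu_k}f_k(y_k)>\varepsilon,$$
for some fixed $\varepsilon>0$. By (b), the measures
$$\sigma_k=\tfrac12\sum_h\nu_k(h)\,(\delta_{hx_k}-\delta_{hy_k})$$
satisfy the hypotheses of Theorem 5.3. But $\sigma_k(f_k)>\varepsilon/2$, a contradiction. ∎

**Proof of Theorem B.** Put $X=M(G)$, and let $X_0$ be the union of its minimal $H$-subflows. Since $H$ is normal, $X_0$ is $G$-invariant, and hence dense.

Let $f\colon X\to[0,1]$ be continuous. Then $N(h)=\|f\circ h-f\|$ is a seminorm on $H$. Take $(\nu_k)$ from Theorem 6.1 for this $N$, and let $\varepsilon_k\to0$ be the suprema appearing there.

Each minimal $H$-subflow $Y\subseteq X$ is the image of an $H$-map $\theta\colon M\to Y$, and $f\circ\theta\in\mathcal L_1$. So on $Y$, the function $T_{\nu_k}f$ is within $\varepsilon_k$ of the constant $\mu(f\circ\theta)$. This bound does not depend on $Y$. By density of $X_0$,
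$$\|T_{\nu_k}f-T_{\nu_l}f\|\le\varepsilon_k+\varepsilon_l.$$
Thus $T_{\nu_k}f$ converges uniformly to a continuous function. The limit is $H$-invariant on $X_0$, hence on $X$. By (P2), it equals $\bar f\circ p$ for some $\bar f\in C(M(K))$. Consequently
$$m(f)=(p_*m)(\bar f)\qquad\text{for every }m\in P_H(X).\tag{4}$$

Every fiber $p^{-1}(y)$ receives an $H$-map from $M$, so it carries an $H$-invariant probability measure $\mu_y$. By (4), any such measure satisfies $\mu_y(f)=\bar f(y)$. As $f$ was arbitrary, $\mu_y$ is unique and depends continuously on $y$. Uniqueness and the normality of $H$ give $g_*\mu_y=\mu_{gy}$ for all $g\in G$.

Equation (4) now says that $m=\int\mu_y\,d(p_*m)(y)$. So $p_*$ is injective on $P_G(X)$. Conversely, if $\lambda\in P_K(M(K))$, then $\int\mu_y\,d\lambda(y)$ is $G$-invariant and projects to $\lambda$. Hence $p_*$ is a continuous affine bijection between compact Hausdorff spaces, and so a homeomorphism. ∎

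**Corollary 6.2.** *Any product of uniquely ergodic $\omega$-narrow groups is uniquely ergodic. If $H$ and $K$ are uniquely ergodic Polish groups, and $K$ acts continuously on a countable discrete set $I$, then $H^I\rtimes K$ is uniquely ergodic.*

*Proof.* Finite products follow from Theorem B by induction. Let $G=\prod_iH_i$. A product of amenable groups is amenable, so $M(G)$ has an invariant measure.

Given $f\in C(M(G))$ and $\varepsilon>0$, choose a finite set $J$ of indices such that $\|f\circ g-f\|\le\varepsilon$ for all $g$ in $Q=\prod_{i\notin J}H_i$. Put $\varphi=\sup_{g\in Q}f\circ g$. Since $Q$ is normal, $\|\varphi\circ h-\varphi\|\le\|f\circ h-f\|$ for all $h\in G$.

Lemma 5.1, applied to $G$, gives a continuous $Q$-invariant function $R\varphi$ within $\varepsilon$ of $f$. By (P2) it factors through $M(G/Q)$, so all invariant measures agree on it. Letting $\varepsilon\to0$, they agree on $f$.

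The last assertion follows by applying Theorem B with kernel $H^I$. ∎

For Theorem C, let $V$ be an identity neighborhood in $H$. Call a nonempty open set $O\subseteq M(H)$ *$V$-transitive* if $VO_1\cap O_2\ne\emptyset$ for all nonempty open $O_1,O_2\subseteq O$. The flow satisfies the *Rosendal criterion* if, for every $V$, every nonempty open set contains a $V$-transitive one.

By [BZ2], $H$ has tractable minimal dynamics if and only if $M(H)$ satisfies the Rosendal criterion. For Polish $H$, this holds if and only if $M(H)$ has a comeager orbit.

**Proof of Theorem C.** It suffices to find, for every $V$, one $V$-transitive subset of $M=M(H)$. Indeed, let $V$ and a nonempty open set $O$ be given. Choose a finite $E\subseteq H$ with $M=\bigcup_{g\in E}g^{-1}O$. If $O'$ is $\bigl(\bigcap_{g\in E}g^{-1}Vg\bigr)$-transitive, then $gO'\cap O$ is nonempty for some $g\in E$, and this set is $V$-transitive.

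So fix $V$, and choose a seminorm $N\le1$ that equals $1$ outside $V$. Define $\mathcal L_c$ and $\partial$ using $N$. Theorem 6.1, applied to $3N$, gives $\nu$ such that
$$|T_\nu f(x)-T_\nu f(y)|<1\qquad(f\in\mathcal L_3,\ x,y\in M).\tag{5}$$

Fix $y\in M$, and put $F=(\operatorname{supp}\nu)y$. For every $x\in M$, the set $(\operatorname{supp}\nu)x$ meets $F^{1/3}$. Otherwise Lemma 5.2 would give $f\in\mathcal L_3$ with $T_\nu f(y)=1$ and $T_\nu f(x)=0$, contradicting (5).

Hence finitely many translates of the closed sets $\{z\}^{1/3}$, for $z\in F$, cover $M$. One of these closed sets therefore has nonempty interior $O$. The $\partial$-diameter of $O$ is at most $2/3$.

We show that $O$ is $V$-transitive. Suppose that $O_1,O_2\subseteq O$ are nonempty and open, with $VO_1\cap O_2=\emptyset$. Define
$$\varphi(x)=\inf\{N(h):x\in hO_1\}.$$
The infimum is over a nonempty set, by minimality. The function $\varphi\colon M\to[0,1]$ is $N$-Lipschitz, equals $0$ on $O_1$, and equals $1$ on $O_2$. In particular, $R\varphi\in\mathcal L_1$.

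If $u\in C(M)$ vanishes outside $O_i$, for $i=1$ or $2$, then $u\varphi$ is continuous. So
$$u\,R\varphi=R(u\varphi)=u\varphi.$$
Therefore $R\varphi$ also equals $0$ on $O_1$ and $1$ on $O_2$. This contradicts the bound on the $\partial$-diameter of $O$. ∎
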